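# Agglomeration-based linear extension operators for Sobolev spaces with $p\le n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Whitney's extension problem for the Sobolev spaces $W^{m,p}(\mathbb R^n)$ and their homogeneous versions: can the restriction of an unknown function to an arbitrary set be extended by a bounded linear operator? Fefferman, Israel and Luli answered this question positively for $p>n$. We give a positive answer for every $m\ge2$ when $p>\max\{1,n/2\}$, and for $m=1$ when $1<p<\infty$, with a bound depending only on $m,n,p$. For $1<p<\infty$, this settles the problem in the plane for every order, and in every dimension for first order spaces and for second order spaces of continuous functions. The proof combines a prolongation operator on agglomerated meshes adapted to a weight with a minimax argument that removes the weight.

**Keywords:** Whitney extension problem, Sobolev spaces, linear extension operators, agglomeration, prolongation operators

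**AMS:** 46E35, 41A05, 54C65

## 1. Introduction

The problem of extending a function from an arbitrary set $S\subset\mathbb R^n$, linearly and with optimal smoothness, goes back to Whitney [25]. It was solved for $C^{1,\omega}$ by Brudnyi and Shvartsman [3] and for $C^m$ by Fefferman [8, 9]. In Sobolev spaces it is trivial for $p=2$, and the answer can be negative for $p=1$ [18]. For $p>n$, bounded linear extension operators were constructed by Shvartsman [21] when $m=1$, by Israel [13] when $m=n=2$, and by Fefferman, Israel and Luli [10] in general.

Much less is known for $p\le n$, where the derivatives of order $m-1$ need not have point values. The sharp results impose conditions on $S$, such as Ahlfors regularity [14] or thickness [20, 24]. For arbitrary compact sets and $m=1$, Tyulenev [23] obtained operators with an arbitrarily small loss in the exponent $p$. The case $m=n=2$, $1<p<2$, was treated for special sets in [7], using a theorem on radially symmetric trees [11], and was related in [4] to an open problem on general weighted trees. The lack of trace theorems on general sets is also identified in [6] as an obstacle in fluid mechanics. We know of no loss-free result for arbitrary sets with $1<p\le n$, $p\ne2$.

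In this paper we obtain such a result by a construction that resembles one in multigrid methods for virtual elements. Antonietti, Berrone, Busetto and Verani [2] merge the cells of nested meshes into irregular elements. They then prolong a function known only through its degrees of freedom, by retaining the available values and filling in the others from a computable polynomial on each element. In this analogy, the virtual function is any $F$ with the given restriction to $S$, and "computable" means "depending only on $F|_S$". The agglomerates are adapted to a weight $w\ge|\nabla^mF|$, and a minimax argument then yields one operator for all $F$.

Several ingredients have earlier sources. The minimax argument is related to extrapolation [19] and to the duality between Lipschitz extension and vertex sparsifiers [17]. Our agglomerates are coverings of Nagata type. The scalar case of our prolongation is a version of the Lipschitz extension theorems in [15, 16], and the vector case is in the spirit of the Lipschitz selections in [3, 12]. The induction on sets of multi-indices is Fefferman's [8], see also [10]. What we add is the reduction to weighted problems, the coarsening strategy, and a separate treatment of the derivatives of order $m-1$ within that induction.

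The paper is organized as follows. Section 2 states the problem and the main theorem. Section 3 describes the coarsening strategy and Section 4 the prolongation operator. Section 5 reduces the theorem to a weighted assumption, which is verified in Section 6. Section 7 discusses what remains open.

We write $a\lesssim b$ if $a\le Cb$ with $C=C(m,n,p)$, unless another dependence is indicated. We denote by $\mathbb P$ the polynomials of degree at most $m-1$, by $\langle u\rangle_B$ the mean of $u$ on an open ball $B$, and by $cB$ the concentric ball with $c$ times the radius. Finally, $D^\alpha:=\partial^\alpha/\alpha!$.

## 2. Model problem

Let $1<p<\infty$, and assume throughout that
$$m=1,\qquad\text{or}\qquad m\ge2\ \text{ and }\ p>n/2 .$$
Let $L^{m,p}(\mathbb R^n)$ be the space of $F\in W^{m,p}_{\rm loc}$ with finite seminorm $\|\nabla^mF\|_p$, and let $X$ be $L^{m,p}(\mathbb R^n)$ or $W^{m,p}(\mathbb R^n)$.

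For $m\ge2$ the elements of $X$ are continuous. For $m=1$ we use the representative $F(x)=\lim_{t\to0}\langle F\rangle_{B(x,t)}$, and equality on $S$ is meant up to a set of zero Bessel capacity $C_{1,p}$. In both cases
$$J=J(S):=\{F\in X:\ F=0\text{ on }S\}$$
is closed in $X$ under convergence in $W^{m,p}_{\rm loc}$, see [1]. The trace space $X|_S=X/J$ carries the quotient seminorm.

**Theorem 2.1.** *For every $S\subset\mathbb R^n$ there is a linear operator $\mathcal E:X|_S\to X$ such that $\mathcal Ef=f$ on $S$ and*
$$\|\mathcal Ef\|_X\le C(m,n,p)\,\|f\|_{X|_S}.$$

It suffices to find a linear projection $P$ of $X$ onto $J$ with norm $\lesssim1$, and to set $\mathcal E(F|_S):=F-PF$.

Fix $q\in(1,p)$, with $q>n/2$ if $m\ge2$, and let $s=(p+q)/2$. An *admissible weight* is a function $w=(M g^s)^{1/s}$, where $0\le g\in L^p$, $g\neq0$, and $M$ is the Hardy–Littlewood maximal operator. Then $g\le w$ a.e. and $\|w\|_p\lesssim\|g\|_p$. Set
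$$\rho(B):=\operatorname*{ess\,inf}_Bw\in(0,\infty).$$
Coifman and Rochberg [5] proved that $\langle(Mf)^\theta\rangle_B\le C(n,\theta)\operatorname{ess\,inf}_B(Mf)^\theta$ for $0<\theta<1$. Taking $\theta=q/s$, we obtain for balls $B'\subset B$ of radii $t'\le t$
$$\langle w^q\rangle_B^{1/q}\lesssim\rho(B),\qquad \rho(B)\le\rho(B')\lesssim(t/t')^{n/q}\rho(B).\tag{2.1}$$
In particular, $\rho$ takes comparable values on nearby balls of comparable radii.

We shall use two standard facts.

**(F1)** Let $\delta\ge0$ be $2$-Lipschitz and $0<c\le1/4$. The set $\{\delta>0\}$ has a smooth partition of unity $\{\varphi_i\}$, subordinate to balls $B(x_i,c\delta(x_i))$ of bounded overlap, with $|\nabla^k\varphi_i|\le C(n,k,c)\,\delta(x_i)^{-k}$. This is Whitney's construction [22, Chapter VI].

**(F2)** A seminormed space $Y$ of dimension $N$ has a basis with $\sum|a_i|\|e_i\|\le N\|\sum a_ie_i\|$, by Auerbach's lemma applied modulo the kernel. Hence a linear map on $Y$ is bounded, up to the factor $N$, by its bounds on this basis. Moreover, by the Hahn–Banach theorem, a bounded linear map from a subspace of a seminormed space into $Y$ extends to the whole space, losing at most the factor $N$.

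## 3. Coarsening strategy

Fix an admissible weight. We identify $z=(x,t)\in\mathbb H:=\mathbb R^n\times(0,\infty)$ with the ball $B(x,t)$, and we give $\mathbb H$ the path metric $d$ with length element $\rho(z)|dz|$. The symbol $\operatorname{Lip}$ refers to $d$. Differentiating the mean value and using (2.1), we have
$$|\nabla u|\le w\ \text{ a.e.}\quad\Longrightarrow\quad\operatorname{Lip}\big(z\mapsto\langle u\rangle_z\big)\lesssim1.\tag{3.1}$$

We now merge balls into agglomerates of prescribed $d$-diameter. A single agglomerate may contain balls of arbitrarily many Euclidean scales.

**Lemma 3.1.** *For every $r>0$ there are functions $\chi_E\ge0$ on $\mathbb H$, with $\sum_E\chi_E=1$, such that the sets $E=\{\chi_E>0\}$ have overlap $\lesssim1$ and*
$$\operatorname{diam}_dE\lesssim r,\qquad\operatorname{Lip}\chi_E\lesssim1/r.$$

*Proof.* By (2.1), $\rho(y,t+|x-y|)\le\rho(x,t)$. Thus, for $t>|x|$,
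$$|\rho(x,t)-\rho(0,t)|\le\rho(0,t-|x|)-\rho(0,t+|x|),$$
and the right-hand side is integrable at infinity. We can therefore define the height
$$h(x,t):=\int_t^1\rho(x,t')\,dt'+\int_1^\infty\big(\rho(x,t')-\rho(0,t')\big)\,dt'.$$
It satisfies $\partial_th=-\rho$ and $h(y,t+|x-y|)\le h(x,t)$. It follows that $\operatorname{Lip}h\lesssim1$, and that each of the nested mesh-size functions
$$\tau_k(x):=\inf\{t>0:\ h(x,t)\le kr\},\qquad k\in\mathbb Z,$$
is either $1$-Lipschitz or identically $+\infty$.

If $\tau_{k-2}$ is finite, let $\{\varphi_{k,i}\}$ be given by (F1) for $\delta_k:=\tau_{k-2}-\tau_{k-1}$ and $c=1/4$. Otherwise take the single function $\varphi_{k,1}=1$. Set
$$\chi_{k,i}(x,t):=\big(1-|h(x,t)/r-k|\big)_+\,\varphi_{k,i}(x).$$

If $h(x,t)\ge(k-1)r$ and $\tau_{k-2}$ is finite, then $t\le\tau_{k-1}(x)$ and
$$r=\int_{\tau_{k-1}(x)}^{\tau_{k-2}(x)}\rho(x,t')\,dt'\le\delta_k(x)\rho(x,t).$$
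Hence $\delta_k(x)>0$ and $|\nabla\varphi_{k,i}(x)|\lesssim\rho(x,t)/r$. The functions $\chi_{k,i}$ thus sum to one, have bounded overlap, and satisfy the Lipschitz bound.

It remains to bound the diameter. Suppose first that $\tau_{k-2}$ is finite. A point of $\{\chi_{k,i}>0\}$ is joined to the graph of $\tau_{k-2}$ by a vertical segment of $d$-length at most $3r$. On this graph $\rho\,\delta_k\le r$, because $\rho$ is nonincreasing in $t$. On the ball supporting $\varphi_{k,i}$, the function $\delta_k$ is comparable to the radius. The graph over this ball therefore has $d$-diameter $\lesssim r$.

If $\tau_{k-2}=\infty$, the whole vertical ray above the point has length at most $3r$. Two such rays come arbitrarily $d$-close, since $w\in L^p$ gives $\rho(x,t)\to0$ uniformly as $t\to\infty$. ∎

## 4. Prolongation operator

In the next result, $Z_0$ plays the role of the functions vanishing on $S$. The prolongation is $L-\tilde L$, which depends only on the class of $F$ modulo $Z_0$.

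**Proposition 4.1.** *Let $\mathcal M\subset\mathbb H$, and let $Y$ be a Euclidean space of dimension $N$ with additional seminorms $|\cdot|_z$, $z\in\mathcal M$. Let $Z_0$ be a subspace of a seminormed space $Z$. Let $L$ map $Z$ linearly to functions $\mathcal M\to Y$, with*
$$\operatorname{Lip}(LF)\le\|F\|\quad(F\in Z),\qquad|LF(z)|_z\le\|F\|\quad(F\in Z_0).$$
*Assume that $R(z):=\sup\{|LF(z)|:F\in Z_0,\ \|F\|\le1\}$ is finite. Then there is a linear map $\tilde L$, equal to $L$ on $Z_0$, such that for all $F\in Z$ and $z\in\mathcal M$*
$$\operatorname{Lip}(\tilde LF)\lesssim\|F\|,\qquad|\tilde LF(z)|_z\lesssim\|F\|,\qquad|\tilde LF(z)|\lesssim R(z)\|F\|.$$
*The hidden constants also depend on $N$.*

*Proof.* We use induction on $N$, the case $N=0$ being trivial. Let $\|F\|\le1$.

The function $R$ is $1$-Lipschitz. For each $l\in\mathbb Z$, multiply $(1-|\log_2R-l|)_+$ by the functions of Lemma 3.1, with $r$ a small multiple of $2^l$. This gives a partition of unity $\{\chi_E\}$ of $\{R>0\}$ with bounded overlap. An agglomerate $E$ of index $l$ satisfies
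$$2^{l-1}<R<2^{l+1}\text{ on }E,\qquad\operatorname{diam}_dE\le2^{l-2},\qquad\operatorname{Lip}\chi_E\lesssim2^{-l}.$$

Fix such an $E$ and a point $z_E\in E$. Choose $F_E$ in the unit ball of $Z_0$ so that $g:=LF_E$ has $|g(z_E)|\ge2^{l-1}$, and put $e=g(z_E)/|g(z_E)|$. On $E$ we have
$$g\cdot e\ge2^{l-2},\qquad|g|\le2^{l+1},\qquad|g(z)|_z\le1.$$
By (F2), the map $F\mapsto LF(z_E)$ on $Z_0$ has a linear extension $\ell_E$ to $Z$ of norm $\lesssim2^l$. On $E$, define
$$L_EF:=LF-LF(z_E)+\ell_EF,\qquad\theta F:=\frac{L_EF\cdot e}{g\cdot e},\qquad L'F:=L_EF-(\theta F)g.$$
Then $|L_EF|\lesssim2^l$, $|\theta F|\lesssim1$ and $\operatorname{Lip}(\theta F)\lesssim2^{-l}$. Hence $L'F$ takes values in $e^\perp$ and $\operatorname{Lip}(L'F)\lesssim1$.

For $F\in Z_0$ we have $L_EF=LF$, so $|L'F(z)|_z\lesssim1$ and $|L'F(z)|\lesssim2^l$. The induction hypothesis on $E$, applied to a constant multiple of $L'$, provides $\tilde L'$. The map $\tilde L_EF:=\tilde L'F+(\theta F)g$ equals $LF$ for $F\in Z_0$. For every $F$ in the unit ball of $Z$, it satisfies
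$$\operatorname{Lip}(\tilde L_EF)\lesssim1,\qquad|\tilde L_EF(z)|_z\lesssim1,\qquad|\tilde L_EF(z)|\lesssim2^l .$$
Thus $\chi_E\tilde L_EF$, extended by zero, has Lipschitz constant $\lesssim1$ on $\mathcal M$. By the bounded overlap, $\tilde L:=\sum_E\chi_E\tilde L_E$ has the required properties. Note that $LF$ vanishes on $\{R=0\}$ when $F\in Z_0$. ∎

## 5. The minimax framework

From now until Section 6.4, $X=L^{m,p}(\mathbb R^n)$. We set $|F|_w:=\operatorname{ess\,sup}|\nabla^mF|/w$ and $X_w:=\{F\in X:|F|_w<\infty\}$.

**Assumption A1.** *For every admissible $w$ and every finite-dimensional subspace $Z\subset X_w$, there is a linear map $P_w:Z\to J$, equal to the identity on $Z\cap J$, with $|P_wF|_w\lesssim|F|_w$.*

The operator in A1 may depend on $w$ in an arbitrary way.

**Theorem 5.1.** *If A1 holds, there is a linear projection of $X$ onto $J$ with norm $\lesssim1$.*

*Proof.* Let $Z\subset X$ be finite-dimensional and not contained in $\mathbb P$. Let $F_1,\dots,F_k\in Z$ represent a $1/2$-net of the unit sphere of $Z/(Z\cap\mathbb P)$. Denote by $\mathcal K$ the convex set of linear maps $Z\to J$ that fix $Z\cap J$ and send $Z\cap\mathbb P$ into $\mathbb P$.

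Given $\lambda_i>0$ with $\sum\lambda_i=1$, let $w$ be the admissible weight generated by
$$g=\Big(\sum_i\lambda_i|\nabla^mF_i|^p\Big)^{1/p}.$$
Then $\|w\|_p\lesssim1$, $Z\subset X_w$, and $P_w\in\mathcal K$. For $a\in\mathbb R^k$, Hölder's inequality gives $|\sum a_i\lambda_i^{1/p}F_i|_w\le|a|_{\ell^{p'}}$. Hence, for a.e. $x$, all rational $a$, and $|\alpha|=m$,
$$\Big|\sum_ia_i\lambda_i^{1/p}\partial^\alpha P_wF_i(x)\Big|\lesssim|a|_{\ell^{p'}}\,w(x).$$
Taking the supremum over $a$ and integrating, we obtain
$$\sum_i\lambda_i\|\nabla^mP_wF_i\|_p^p\le C_1=C_1(m,n,p).\tag{5.1}$$
If some $\lambda_i$ vanish, averaging $\lambda$ with the uniform distribution gives (5.1) with $2C_1$.

Consider the open convex set
$$\big\{b\in\mathbb R^k:\ \text{for some }P\in\mathcal K,\ \ b_i>\|\nabla^mPF_i\|_p^p\ \text{ for all }i\big\}.$$
It contains $(3C_1,\dots,3C_1)$. Otherwise, since the set is closed under increasing coordinates, separation would give a probability vector $\lambda$ with $\lambda\cdot b\ge3C_1$ on it, contradicting (5.1). Thus some $P_Z\in\mathcal K$ has norm at most $2(3C_1)^{1/p}$.

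The space $J/(J\cap\mathbb P)$ is a closed subspace of $X/\mathbb P$, so it is reflexive. Take weak limits of $P_ZF$ in this space along a cofinal ultrafilter on the subspaces $Z$. This gives a linear map $X\to J/(J\cap\mathbb P)$ of norm $\lesssim1$ that is the quotient map on $J$. Lift it to $J$, by the identity on $J$ and linearly on an algebraic complement. ∎

## 6. Stability analysis

We verify A1, first for $m=1$ and then for $m\ge2$ with $S$ finite.

### 6.1. First order spaces

**Proposition 6.1.** *If $m=1$, Assumption A1 holds for every $S$.*

*Proof.* Let $e(x,t):=\int_0^t\rho(x,t')\,dt'$. Since $\rho(B)\le\langle w\rangle_B$, the function $e(\cdot,1)$ is dominated by the Bessel potential of order one of $w\in L^p$. It is therefore finite outside a set of zero capacity [1]. Let $S'$ consist of the points of $S$ at which it is finite and a fixed basis of $Z_0:=Z\cap J$ vanishes. Then $S\setminus S'$ has zero capacity. If $S'$ is empty, then $J=X$ and there is nothing to prove.

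Otherwise let $LF(z):=\langle F\rangle_z$ on $\mathcal M=\mathbb H$, with $\|F\|$ a constant multiple of $|F|_w$ and with $|\cdot|_z=0$. By (3.1), $R(x,t)\lesssim e(x,t)$ for $x\in S'$. So $R$ is finite everywhere, and Proposition 4.1 applies.

For $|F|_w\le1$, put $u=\tilde LF$. Then $|\nabla_{x,t}u(x,t)|\lesssim\rho(x,t)\le w(x)$ a.e. Consequently $P_wF:=\lim_{t\to0}u(\cdot,t)$ exists in $L^p_{\rm loc}$, with
$$|\nabla P_wF|\lesssim w,\qquad|P_wF-u(\cdot,t)|\lesssim tw.$$
Clearly $P_wF=F$ for $F\in Z_0$. For $x\in S'$,
$$|\langle P_wF\rangle_{B(x,t)}|\lesssim|u(x,t)|+t\rho(x,t)\lesssim e(x,t)\to0\qquad(t\to0).$$
Hence $P_wF\in J$. ∎

### 6.2. Local spaces and bases

Let now $m\ge2$, so that $2q>n$, and let $S$ be finite. For $B=B(x,t)$, set
$$|F|_B:=\operatorname*{ess\,sup}_B\frac{|\nabla^mF|}{w},\qquad\|F\|_B:=|F|_B+\frac{\sup_B|F|}{t^m\rho(B)}.$$
Let $X(B)$ be the space on which this norm is finite, and $J(B)$ its subspace of functions vanishing on $S\cap B$. Put
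$$\kappa_B(F):=\inf_{G\in J(B)}\|F-G\|_B.$$
Restriction to a sub-ball of comparable radius is bounded for both $\|\cdot\|$ and $\kappa$. By (F2) there is a linear map $\mathcal G_B:\mathbb P\to J(B)$ such that
$$\|Q-\mathcal G_BQ\|_B\lesssim\kappa_B(Q).\tag{6.1}$$
Here we use that $\kappa_B(Q)=0$ implies $Q\in J(B)$.

Define the polynomial projection $\Pi_BF\in\mathbb P$ by $\langle\partial^\alpha(F-\Pi_BF)\rangle_B=0$ for $|\alpha|\le m-1$.

**Lemma 6.2.** *We have $\|F-\Pi_BF\|_B\lesssim|F|_B$. If $\|F\|_B\le1$, then a.e. on $B$*
$$|\nabla^kF|\lesssim t^{m-k}\rho(B)\quad(k\le m-2),\qquad|\nabla^{m-1}F|\lesssim t\,(\rho(B)\,w)^{1/2}\le tw.\tag{6.2}$$

*Proof.* Normalize $t=\rho(B)=1$ and $|F|_B\le1$, and put $u=F-\Pi_BF$. The Poincaré inequality, (2.1) and the embedding $W^{2,q}\subset L^\infty$ give $|\nabla^ku|\lesssim1$ for $k\le m-2$. Following Hedberg's splitting of the Riesz potential [1], and using (2.1), we also have
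$$|\nabla^{m-1}u(y)|\lesssim\sum_{j\ge0}2^{-j}\langle w\rangle_{B(y,2^{1-j})}\lesssim\sum_{j\ge0}2^{-j}\min\{w(y),4^j\}\lesssim w(y)^{1/2}.$$
If $\|F\|_B\le1$, the coefficients of $\Pi_BF$ are bounded, and (6.2) follows. ∎

By (6.2), multiplication by functions that are smooth at the scale of $B$ is bounded on $X(B)$. Morrey's inequality with exponent $2q>n$ also gives, on any ball $B'$ of radius $t'$,
$$|\nabla a|\le w^{1/2}\quad\Longrightarrow\quad\operatorname{osc}_{B'}a\lesssim t'\rho(B')^{1/2}.\tag{6.3}$$

Write $\beta<\alpha$ if $|\beta|<|\alpha|$, or if the degrees agree and $\beta$ precedes $\alpha$ lexicographically. This order is compatible with addition. A *label* is a subset $A$ of $\mathcal I:=\{\alpha:|\alpha|\le m-2\}$. We define a strict partial order on labels by
$$A'\succ A\quad\iff\quad\#A'>\#A,\ \text{ or }\ \#A'=\#A\text{ and }\sum_{\alpha\in A'}\alpha<\sum_{\alpha\in A}\alpha.$$

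For $\beta\in\mathcal I$, let $[G]_\beta:=t^{|\beta|-m}D^\beta G(x)/\rho(B)$. By (6.2), $|[G]_\beta|\lesssim\|G\|_B$. For $\Lambda\ge1$, an *$(A,\Lambda)$-basis* of $B$ is a family $G_\alpha\in J(B)$, $\alpha\in A$, such that
$$\|G_\alpha\|_B\le\Lambda,\qquad[G_\alpha]_\beta=\delta_{\alpha\beta}\quad(\alpha,\beta\in A).$$

**Lemma 6.3.** *There is $C_2=C_2(m,n,p)$ with the following property. Let $0<\eta<1$. Suppose that $B$ has an $(A,\Lambda)$-basis, but no $(A',C_2\Lambda^2/\eta)$-basis with $A'\succ A$. Then:*

*(a) $|[G_\alpha]_\beta|\le\eta$ for $\alpha\in A$ and $\beta<\alpha$.*

*(b) $\big|[G]_\beta-\sum_{\alpha\in A}[G]_\alpha[G_\alpha]_\beta\big|\le\eta\|G\|_B$ for $G\in J(B)$ and $\beta\in\mathcal I$.*

*(c) If $\eta$ is small enough in terms of $\Lambda$, then $\alpha\in A$ and $\alpha+e_i\in\mathcal I$ imply $\alpha+e_i\in A$.*

*Proof.* If (a) fails, then $\beta\notin A$. Put $G'_\beta=G_\alpha/[G_\alpha]_\beta$, and replace each other $G_{\alpha'}$ by $G_{\alpha'}-[G_{\alpha'}]_\beta G'_\beta$. This is an excluded basis, with label $(A\setminus\{\alpha\})\cup\{\beta\}$.

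If (b) fails, again $\beta\notin A$. The same elimination with pivot $G-\sum[G]_\alpha G_\alpha$ gives an excluded basis with label $A\cup\{\beta\}$.

For (c), suppose that $\beta=\alpha+e_i\in\mathcal I\setminus A$, and let $G(y)=t^{-1}(y_i-x_i)G_\alpha(y)$. Then $\|G\|_B\lesssim\Lambda$ and $[G]_\beta=1$. For $\alpha'\in A$, part (a) gives $|[G]_{\alpha'}|\le\eta$ if $\alpha'<\beta$, and $|[G_{\alpha'}]_\beta|\le\eta$ if $\alpha'>\beta$. Now (b) yields $1\lesssim\Lambda\eta$, a contradiction. ∎

**Lemma 6.4.** *For each $\Lambda$ there is $\Gamma(\Lambda)\ge\Lambda$ with the following property. If $B$ has an $(A,\Lambda)$-basis $(G_\alpha)$ and $0<\delta\le1$, then one of the following holds.*

*(i) $\delta B$ has an $(A',\Gamma(\Lambda))$-basis with $A'\succ A$.*

*(ii) The functions $\delta^{m-|\alpha|}\rho(\delta B)\rho(B)^{-1}G_\alpha$ form an $(A,\Gamma(\Lambda))$-basis of $\delta B$.*

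*Proof.* Normalize $t=\rho(B)=1$. Constants may depend on $\Lambda$, and brackets refer to $B$. For labels with $\#A''=\#A$, put $\deg A''=\sum_{\beta\in A''}|\beta|$ and
$$\Delta(A''):=\delta^{\deg A''}\,\big|\det([G_\alpha]_\beta)_{\alpha\in A,\,\beta\in A''}\big|.$$
If some maximizer of $\Delta$ has degree less than $\deg A$, call it $A'$, so that $A'\succ A$. Otherwise let $A'=A$. Since the determinants are bounded and $\Delta(A)=\delta^{\deg A}$, in both cases $\Delta(A'')\lesssim\Delta(A')$ for all $A''$.

Let $G'_\beta$, $\beta\in A'$, be the linear combinations of the $G_\alpha$ with $[G'_\beta]_{\beta'}=\delta_{\beta\beta'}$ on $A'$. Cramer's rule gives
$$|[G'_\beta]_\gamma|\lesssim\delta^{|\beta|-|\gamma|}\qquad(\gamma\in\mathcal I).$$
As $G'_\beta=\sum_{\alpha\in A}[G'_\beta]_\alpha G_\alpha$, we get $\|G'_\beta\|_B\lesssim\delta^{|\beta|-m+2}$. Taylor's formula with remainder of order $m-2$ and (6.2) then give $\sup_{\delta B}|G'_\beta|\lesssim\delta^{|\beta|}$. Therefore, by (2.1),
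$$\big\|\delta^{m-|\beta|}\rho(\delta B)\,G'_\beta\big\|_{\delta B}\lesssim1+\delta^2\rho(\delta B)\lesssim1 .$$
These functions form the required basis. ∎

### 6.3. The multilevel construction

**Proposition 6.5.** *For each $\Lambda$ there are $c\in(0,1]$ and $C$, depending only on $\Lambda,m,n,p$, with the following property. If $B$ has an $(A,\Lambda)$-basis, there is a linear map $P_B:X(B)\to J(cB)$ such that*
$$\|P_BF\|_{cB}\le C\|F\|_B,\qquad P_BG=G|_{cB}\quad\text{for }G\in J(B).$$

*Proof.* We use downward induction on the finitely many labels. Assume the statement for all $A'\succ A$ and all values of $\Lambda$. For a maximal label this assumption is empty.

Normalize $B=B(0,1)$ and $\rho(B)=1$, so that $w\ge1$ on $B$. Let $\|F\|_B\le1$. Constants may depend on $\Lambda$. All choices below are independent of $F$, and all objects built from $F$ are linear in it. For a ball $z\subset B$ of radius $t$, (2.1) gives
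$$t\rho(z)^{1/2}\lesssim t^{1-n/(2q)}\le1.\tag{6.4}$$

**Step 1: choice of constants.** By (6.2)–(6.4), the matrix $(D^\beta G_\alpha(y))_{\alpha,\beta\in A}$ is close to the identity for $|y|\le c_1$, where $c_1\le1/4$ is small in terms of $\Lambda$. For such $y$, let $G_\alpha^y$ be the linear combinations of the basis functions with $D^\beta G^y_\alpha(y)=\delta_{\alpha\beta}$ on $A$. Suitable multiples of them form an $(A,\Lambda_0)$-basis of $B(y,1/2)$, where $\Lambda_0=\Lambda_0(\Lambda)\ge\Lambda$. We choose in turn
$$\Lambda_1=\Gamma(\Lambda_0),\qquad\eta\text{ small in terms of }\Lambda_1,\qquad\Lambda_2=\max\{\Lambda_1,C_2\Lambda_1^2/\eta\},\qquad\Lambda_3=\Gamma(\Lambda_2).$$

Call a ball *saturated* if it has no $(A',\Lambda_2)$-basis with $A'\succ A$. Call it *resolved* if it has an $(A',\Lambda_3)$-basis with $A'\succ A$, or if it contains at most one point of $S$.

The conclusion holds on resolved balls. In the first case this is the induction hypothesis. In the second, use $F\mapsto F-F(y)$ if $y$ is the point of $S$, and the identity if there is none. Moreover, by Lemma 6.4,
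$$B(y,t)\text{ unresolved},\ t'\ge t\quad\Longrightarrow\quad B(y,t')\text{ saturated}.\tag{6.5}$$

Put $c_0=c_1/100$ and $B_0=B(0,c_0)$. If $B_0$ is resolved, we are done. Assume that it is not. Then $B$ is saturated, and Lemma 6.3 applies to it. Define
$$A^*:=\{\alpha+e_i:\ \alpha\in A,\ |\alpha|=m-2,\ 1\le i\le n\},$$
$$V:=\operatorname{span}\{x^\beta:\ |\beta|\le m-1,\ \beta\notin A\cup A^*\}.$$
By Lemma 6.3(c), $V$ is invariant under translations. We write $\operatorname{top}F:=(D^\beta F)_{|\beta|=m-1}$ and $Y:=\operatorname{top}V$. Let $\mathcal M$ be the set of saturated balls contained in $B(0,c_1/2)$.

**Step 2: estimates on saturated balls.** Let $z=B(y,t)\in\mathcal M$. Apply Lemma 6.4 to $B(y,1/2)$. Alternative (i) is excluded, so multiples of the $G_\alpha^y$ form an $(A,\Lambda_1)$-basis of $z$. In particular,
$$|D^\beta G_\alpha^y(y)|\lesssim t^{|\alpha|-|\beta|}\le t\qquad(\alpha\in A,\ |\beta|<|\alpha|).\tag{6.6}$$
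We also claim that
$$\|Q\|_z\lesssim\kappa_z(Q)+\frac{|\operatorname{top}Q|}{t\rho(z)}\qquad(Q\in V).\tag{6.7}$$
Indeed, $[Q]_\alpha=0$ on $z$ for $\alpha\in A$. Apply Lemma 6.3(b) on $z$ to any $G\in J(z)$. This gives $|[Q]_\beta|\le C(\Lambda_1)\|Q-G\|_z+\eta\|Q\|_z$ for all $\beta\in\mathcal I$. Summing over $\beta$ and absorbing the last term proves (6.7).

**Step 3: the top order remainder.** For each $\gamma\in A^*$, fix a representation $\gamma=\alpha+e_i$ with $\alpha\in A$. For $|y|\le c_1$, set
$$H_\gamma^y(x):=(x_i-y_i)G_\alpha^y(x),\qquad v_\gamma(y):=(\operatorname{top}H_\gamma^y)(y).$$
The $\beta$-component of $v_\gamma(y)$ is $D^{\beta-e_i}G_\alpha^y(y)$ if $\beta_i>0$, and zero otherwise. It thus involves only derivatives of order at most $m-2$.

By Lemma 6.3(a), the matrix of the $A^*$-components of the vectors $v_\gamma(0)$ is bounded, and is unitriangular up to entries of size at most $\eta$. For $\eta$ and $c_1$ small in terms of $\Lambda$, the corresponding matrix has a bounded inverse for all $|y|\le c_1$.

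Define $a_\alpha(y)$, $\alpha\in A$, by
$$D^\beta F(y)=\sum_{\alpha\in A} a_\alpha(y)D^\beta G_\alpha(y)\qquad(\beta\in A).$$
Then define $b_\gamma(y)$, $\gamma\in A^*$, by requiring that
$$T(y):=\operatorname{top}F(y)-\sum_\alpha a_\alpha(y)\operatorname{top}G_\alpha(y)-\sum_\gamma b_\gamma(y)v_\gamma(y)$$
belong to $Y$, that is, have vanishing $A^*$-components.

By (6.2), $a_\alpha$, $v_\gamma$ and the inverse matrices are bounded and have gradients $\lesssim w^{1/2}$. The vectors $\operatorname{top}F$ and $\operatorname{top}G_\alpha$ are $\lesssim w^{1/2}$, have gradients $\lesssim w$, and enter $b_\gamma$ and $T$ linearly. The product rule therefore gives, on $B(0,c_1)$,
$$|b_\gamma|+|T|\lesssim w^{1/2},\qquad|\nabla T|\lesssim w.$$
Multiply $T$ by a smooth cutoff supported in $B(0,c_1)$ and equal to one on $B(0,c_1/2)$. By (3.1), $LF(z):=\langle T\rangle_z$ satisfies $\operatorname{Lip}(LF)\lesssim1$ on $\mathcal M$.

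**Step 4: reduction to $V$.** For $z=B(y,t)\in\mathcal M$ we construct $r_zF\in V$ such that
$$\operatorname{top}r_zF=LF(z),\qquad\kappa_z(F-r_zF)\lesssim1.\tag{6.8}$$
Write $\rho=\rho(z)$ and $\bar b_\gamma=\langle b_\gamma\rangle_z$, so that $|\bar b_\gamma|\lesssim\rho^{1/2}$. For $\alpha\in A$, put $a'_\alpha=\sum_\gamma\bar b_\gamma D^\alpha H_\gamma^y(y)$. By (6.6), $|a'_\alpha|\lesssim t\rho^{1/2}\lesssim1$. Let
$$G:=\sum_\alpha a_\alpha(y)G_\alpha+\sum_\gamma\bar b_\gamma H_\gamma^y-\sum_\alpha a'_\alpha G_\alpha^y\ \in J(z).$$
Then $D^\alpha(F-G)(y)=0$ for $\alpha\in A$. On $z$ we have $|\nabla^mH_\gamma^y|\lesssim tw+w^{1/2}$ and $\rho\le w$. Together with (6.4), this gives $|G|_z\lesssim1$.

By (6.3), $a_\alpha$, $v_\gamma$ and the derivatives of order $m-2$ of $G^y_\alpha$ oscillate on $z$ by $\lesssim t\rho^{1/2}$. In particular,
$$\langle\operatorname{top}H_\gamma^y\rangle_z=v_\gamma(y)+O(t\rho^{1/2}).$$
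In the difference between $\operatorname{top}(F-G)$ and $T$, each of these errors, and each $a'_\alpha$, multiplies a quantity whose absolute value has mean $\lesssim\rho^{1/2}$ on $z$. Hence
$$\langle\operatorname{top}(F-G)\rangle_z=LF(z)+O(t\rho).$$

Let $r_zF\in\mathbb P$ have top part $LF(z)$, and the same derivatives of order at most $m-2$ at $y$ as $F-G$. It belongs to $V$ by translation invariance. The function $u=F-G-r_zF$ satisfies $|u|_z\lesssim1$ and $|\langle\operatorname{top}u\rangle_z|\lesssim t\rho$, and its derivatives of order at most $m-2$ vanish at $y$. Lemma 6.2, applied to $u-\Pi_zu$, gives $\|\Pi_zu\|_z\lesssim1$. Thus $\|u\|_z\lesssim1$, which proves (6.8).

**Step 5: computable polynomials.** Equip $Y$ with the seminorms
$$|\xi|_z:=\min\{\kappa_z(Q):\ Q\in V,\ \operatorname{top}Q=\xi\}.$$
For $F\in J(B)$, (6.8) gives $|LF(z)|_z\le\kappa_z(r_zF)\lesssim1$. Also $|LF(z)|\lesssim\rho(z)^{1/2}$. Proposition 4.1, with $Z=X(B)$ and $Z_0=J(B)$, therefore provides $\tilde L$.

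By (F2), the restriction of $r_z$ to $J(B)$ has a linear extension $r'_z:X(B)\to V$ with $\kappa_z(r'_zF)\lesssim1$. By (F2) again, $\operatorname{top}:V\to Y$ has a linear right inverse $\sigma_z$ with $\kappa_z(\sigma_z\xi)\lesssim|\xi|_z$. Set
$$Q_zF:=r_zF-r'_zF-\sigma_z\big(\tilde LF(z)-\operatorname{top}r'_zF\big)\ \in V.$$
Then
$$Q_z=0\text{ on }J(B),\qquad\kappa_z(F-Q_zF)\lesssim1,\qquad\operatorname{top}Q_zF=(L-\tilde L)F(z).\tag{6.9}$$

**Step 6: assembly.** Consider the mesh-size function
$$\delta(x):=\inf\{|x-y|+t:\ B(y,t)\text{ unresolved}\}.$$
It is $1$-Lipschitz and satisfies $\delta(x)\le|x|+c_0$. It has a positive lower bound because $S$ is finite.

Apply (F1) with a small constant $c_2$, and keep the finitely many balls $B_i=B(x_i,c_2\delta_i)$ that meet $B_0$, where $\delta_i=\delta(x_i)$. For these, $\delta_i\le3c_0$ and $|x_i|\le2c_0$. The ball $B_i^*=B(x_i,\delta_i/2)$ is resolved. For $c_2$ small, we thus have uniformly bounded maps $P_i:X(B_i^*)\to J(B_i)$ that act by restriction on $J(B_i^*)$.

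By the definition of $\delta$ and (6.5), there is $y_i$ with $|y_i-x_i|\le2\delta_i$ such that
$$z_i':=B(y_i,2\delta_i)\qquad\text{and}\qquad z_i:=B(y_i,12\delta_i)$$
are saturated. Both lie in $B(0,44c_0)$, so they belong to $\mathcal M$. Put $Q_i:=Q_{z_i}F$.

If $B_i$ meets $B_j$, then $\delta_i/2\le\delta_j\le2\delta_i$ and $z_j'\subset z_i\cap z_j$. By (6.9),
$$\kappa_{z_j'}(Q_i-Q_j)\lesssim1,\qquad|\operatorname{top}(Q_i-Q_j)|\lesssim d(z_i,z_j)\lesssim\delta_j\rho(z'_j).$$
Apply (6.7) on $z_j'$. Since polynomials have comparable norms on nearby comparable balls,
$$\|Q_i-Q_j\|_{B_i}\lesssim1.\tag{6.10}$$

Let
$$F_i:=F-Q_i-\mathcal G_{B_i^*}(\Pi_{B_i^*}F-Q_i).$$
Since $B_i^*\subset z_i$, Lemma 6.2, (6.1) and (6.9) give $\|F_i\|_{B_i^*}\lesssim1$. On $B_0$ define
$$P'F:=\sum_i\varphi_i\,(F-Q_i-F_i+P_iF_i)=F-\sum_i\varphi_iQ_i+\sum_i\varphi_i(P_iF_i-F_i).$$
The first expression shows that $P'F$ vanishes on $S$. If $F\in J(B)$, then $Q_i=0$ and $F_i\in J(B_i^*)$, so $P'F=F$.

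On $B_j\cap B_0$ we have $\nabla^m\sum_i\varphi_iQ_i=\nabla^m\sum_i\varphi_i(Q_i-Q_j)$. Thus the second expression, (6.2), (6.10) and the bounded overlap give $|P'F|_{B_0}\lesssim1$.

To obtain the full norm, let $Q:=\Pi_{B_0}(P'F-F)$. By Lemma 6.2, $\kappa_{B_0}(Q)\lesssim1$. Also $Q=0$ for $F\in J(B)$. Hence
$$P_BF:=P'F-\mathcal G_{B_0}Q=(P'F-\Pi_{B_0}P'F)+\Pi_{B_0}F+(Q-\mathcal G_{B_0}Q)$$
has all the required properties. ∎

**Proposition 6.6.** *If $m\ge2$ and $S$ is finite, Assumption A1 holds.*

*Proof.* Every ball has an $(\emptyset,1)$-basis. Let $c$ be the corresponding constant in Proposition 6.5, and choose $B$ with $S\subset\frac c2B$. Let $\zeta$ be a cutoff at the scale of $B$, supported in $cB$ and equal to one on $\frac c2B$.

For $F\in J\cap X_w$, Lemma 6.2 gives $\kappa_B(\Pi_BF)\lesssim|F|_w$. By (F2), the restriction of $\Pi_B$ to $J\cap X_w$ extends to a linear map $\ell:X_w\to\mathbb P$ with $\kappa_B(\ell F)\lesssim|F|_w$. Set
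$$F'=F-\Pi_BF+\ell F,\qquad F''=F'-\mathcal G_B\ell F,\qquad P_wF=F'+\zeta\,(P_BF''-F'').$$
Then $\|F''\|_B\lesssim|F|_w$, so $|P_wF|_w\lesssim|F|_w$. On $S$ we have $P_wF=\mathcal G_B\ell F+P_BF''=0$. For $F\in J\cap X_w$ we have $F'=F$ and $F''\in J(B)$, so $P_wF=F$. ∎

### 6.4. Proof of Theorem 2.1

Let first $X=L^{m,p}(\mathbb R^n)$. Theorem 5.1 and Propositions 6.1 and 6.6 give the result for $m=1$, and for $m\ge2$ with $S$ finite.

For $m\ge2$ and arbitrary $S$, choose a finite $S_0\subset S$ such that
$$\mathcal N:=J(S_0)\cap\mathbb P=J(S)\cap\mathbb P.$$
For finite $S'$ with $S_0\subset S'\subset S$, we have uniformly bounded projections onto $J(S')\subset J(S_0)$. Take their pointwise weak limit in the reflexive space $J(S_0)/\mathcal N$, along a cofinal ultrafilter on the sets $S'$. Evaluation at a point of $S$ is a continuous functional on this space. The limit therefore maps into $J(S)/\mathcal N$, and it is the quotient map on $J(S)$. We lift it as in Theorem 5.1.

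Now let $X=W^{m,p}(\mathbb R^n)$. Take a partition of unity $\{\zeta_\nu\}$ with uniformly bounded derivatives, subordinate to unit balls $B_\nu$ of bounded overlap. Let $P_\nu$ be the homogeneous projection for the set $S\cup(\mathbb R^n\setminus2B_\nu)$, and put
$$PF:=\sum_\nu P_\nu(\zeta_\nu F).$$
Each term vanishes on $S$ and outside $2B_\nu$. By the Friedrichs inequality, its $W^{m,p}$-norm is $\lesssim\|F\|_{W^{m,p}(B_\nu)}$. If $F$ vanishes on $S$, the term equals $\zeta_\nu F$. Thus $P$ is a projection onto $J(S)$ with norm $\lesssim1$. ∎

## 7. Conclusions

We have shown that restrictions of Sobolev functions to arbitrary sets have bounded linear extension operators for $m=1$, $1<p<\infty$, and for $m\ge2$, $\max\{1,n/2\}<p<\infty$. The minimax framework allows the mesh to depend on the functions being extended. The prolongation on agglomerates then supplies the derivatives of order $m-1$, which cannot be read off pointwise.

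Two questions are left open. First, for $m\ge3$ the elements of $W^{m,p}$ are already continuous when $n/m<p\le n/2$, and our proof does not cover this range. It needs $2q>n$ in Lemma 6.2 and in the arguments based on it. Second, the Hahn–Banach theorem and weak compactness make our operator non-constructive, so it does not yield an efficient interpolation algorithm.
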